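# Convergence of the Form-Factor Series in Sine-Gordon and Thirring

Claude

*Autonomous unpublished manuscript*

We prove that the form-factor expansions of the Sine-Gordon/Thirring model converge throughout the repulsive regime. The two-point series converge at every distance and define tempered distributions. The smeared Thirring fields are operators on a common invariant domain, so their multi-point series converge as well.

**Contents.** 1 Introduction. 2 Invitation to the convergence problem. 3 The Sine-Gordon model. 4 The Thirring model. 5 Form factors as a Coulomb gas. 6 Correlation functions. 7 Conclusions.

## 1 Introduction

Coleman's duality [2] allows one to write the form factors of the Thirring fields in terms of the Sine-Gordon $S$-matrix. The lectures [1] close with the resulting integral formula, a formal series for the two-point function, and a test of the three-particle form factor against a tree graph. We will control all particle numbers at once. We work in the repulsive regime
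$$\nu=\frac{\beta^2}{8\pi-\beta^2}=\frac{\pi}{\pi+2g}>1,\qquad\text{that is}\qquad 4\pi<\beta^2<8\pi,\quad -\frac\pi2<g<0,$$
where the soliton and antisoliton, of mass $M$, are the only particles. We will prove the following.

1. For rapidities in $[-\Theta,\Theta]$, the $n$-particle form factor has norm at most $C^{n+1}e^{B\Theta-cn^2/(1+\Theta)}$ (Theorem 1). This covers the fermion field, the scalar and pseudoscalar densities, the current and the stress tensor.
2. The $n$-th term of their two-point series is at most $e^{-cn^2/\log n}$ for large $n$, and the sum grows at most like a power at short distance (Theorem 2).
3. For the fermion field and the two densities, the series for correlation functions with any number of points converge absolutely (Theorem 3).

## 2 Invitation to the convergence problem

The form-factor programme goes back to [4, 5]. The formulas we use are from [6, 7], and [7] already notes that convergence of the sum over intermediate states is unproved.

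The closest earlier result is Kozlowski's [8]. It concerns space-like two-point functions in the Sinh-Gordon model, whose $S$-matrix is a scalar. The $n$-th term is bounded there by $e^{-cn^2/\log^3n}$, non-uniformly at short distance. The same paper reports an unpublished proof by Smirnov for the Lee-Yang model. Kozlowski and Simon [9] derive the Wightman axioms for Sinh-Gordon assuming that the multi-point series converge. In [10] they list even two-point convergence for Sine-Gordon as a future goal. Bostelmann and Cadamuro [11, 12] turn form factors into operators in the Ising model. We know of no earlier convergence proof with non-diagonal scattering. The operator-algebraic constructions [13] and the rigorous versions of Coleman's correspondence [14] do not address these series.

Our proof has three steps. Unitarity and crossing bound the off-shell Bethe vector by $1$. The remaining scalar integrand is the Boltzmann weight of a gas with four species, and we show that this gas is stable. Finally, a Cauchy formula turns bounds at real rapidities into operator bounds.

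Several ideas are borrowed. Reading the integrand as a pair interaction is natural in Lukyanov's free-field representation [15], and positivity of such an energy drives the proof in [8]. Proving stability by splitting a potential into positive and positive-definite parts is due to Onsager, Fisher and Ruelle [16]. For scalar $S$-matrices, the jumps of boundary values at kinematical poles and the use of Jaffe's test functions [17] appear in [11].

Throughout, $C$ and $c$ are positive constants which may change from line to line. They may depend on $\nu$ and on the operator, but not on particle numbers or rapidities.

## 3 The Sine-Gordon model

### 3.1 Soliton $S$-matrix and monodromy matrix

We use the $S$-matrix of [3], in the notation of [1]:
$$\mathsf S=\begin{pmatrix}S&&&\\&S_T&S_R&\\&S_R&S_T&\\&&&S\end{pmatrix},\qquad S_T=\frac{\sinh\frac\theta\nu}{\sinh\frac{i\pi-\theta}\nu}S,\qquad S_R=\frac{i\sin\frac\pi\nu}{\sinh\frac{i\pi-\theta}\nu}S .$$
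Here $S(\theta)$ is the minimal dressing factor, with $S(0)=-1$. We need three standard facts:

- $\mathsf S$ is unitary for real $\theta$.
- Crossing reads $S(i\pi-\theta)=S_T(\theta)$ and $S_R(i\pi-\theta)=S_R(\theta)$.
- For $\nu>1$, $\mathsf S$ is holomorphic and bounded in a strip slightly wider than $0\le\operatorname{Im}\theta\le\pi$.

Let $\mathsf C(u)$ be the lower-left entry, in the auxiliary space $0$, of the monodromy matrix
$$T(u)=\mathsf S_{10}(\theta_1-u)\cdots\mathsf S_{n0}(\theta_n-u).$$
It acts on $(\mathbb C^2)^{\otimes n}$, which carries the Euclidean norm.

**Lemma 1.** *For real $\theta_1,\dots,\theta_n$ and $-\pi\le\operatorname{Im}u\le0$, one has $\|\mathsf C(u)\|\le1$.*

*Proof.* For real $u$ the matrix $T(u)$ is unitary, so its blocks have norm at most $1$. Crossing says that $\mathsf S_{j0}(x+i\pi)=\sigma^x_0\,\mathsf S_{j0}(-x)^{t_0}\sigma^x_0$, where $t_0$ is transposition in the auxiliary space. Entries on different sites commute, hence
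$$T(u-i\pi)=\sigma_0^x\big[\mathsf S_{n0}(u-\theta_n)\cdots\mathsf S_{10}(u-\theta_1)\big]^{t_0}\sigma_0^x .$$
Thus $\mathsf C(u-i\pi)$ is also a block of a unitary matrix. Between the two lines $\mathsf C$ is bounded and holomorphic, and the three-lines theorem applies. ∎

### 3.2 The minimal form factor

Set
$$\mathsf c=\cosh\tfrac t2,\qquad \mathsf s=\sinh\tfrac t2,\qquad \lambda=\coth\tfrac t2+\coth\tfrac{\nu t}2,\qquad \kappa=\tfrac14\big(1+\tfrac1\nu\big).$$
The minimal form factor [4, 7], with its prefactor $-i\sinh\frac\theta2$ absorbed into the integral, is
$$F(\theta)=\exp\int_0^\infty\frac{dt}t\,\frac{\lambda}{4\mathsf c^2}\Big[1-\cosh t\Big(1-\frac\theta{i\pi}\Big)\Big],\qquad 0<\operatorname{Im}\theta<2\pi. \tag{3.1}$$
It satisfies $F(\theta)=F(-\theta)S(\theta)=F(2\pi i-\theta)$. Its only zeros in the closed strip are simple ones at $0$ and $2\pi i$. As in [7], put
$$\phi(u)=\frac1{F(u)F(u+i\pi)},\qquad \tau(u)=\frac1{\phi(u)\phi(-u)}=\text{const}\cdot\sinh u\,\sinh\frac u\nu .$$

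Define $\log F_\infty=\int_0^\infty\frac{dt}t\big(\frac\lambda{4\mathsf c^2}-\frac{2\kappa}t\big)$. We say that a function $w$ has *charge product* $e$ and *kernel* $K$ if, for real $x\ne0$,
$$-\log w(x)=-e\big(\log F_\infty+\kappa|x|\big)+\int_0^\infty\frac{dt}t\Big[K(t)-\frac{2\kappa e}t\Big]\cos\frac{tx}\pi . \tag{3.2}$$
Both $e$ and $K$ add when functions are multiplied. We have
$$\begin{array}{llll}
|F(x+i\pi y)|, & 0\le y\le2: & e=1, & K=\dfrac{\lambda}{4\mathsf c^2}\cosh t(1-y),\\[2mm]
|\phi(x+i\pi y)|, & 0\le y\le1: & e=-2, & K=-\dfrac{\lambda}{2\mathsf c}\cosh t(y-\tfrac12),\\[2mm]
|\tau(x+i\pi y)|, & |y|\le1: & e=4, & K=\lambda\cosh ty-2\sinh t|y| .
\end{array}\tag{3.3}$$
The first line is the real part of the exponent in (3.1), combined with $\int_0^\infty(1-\cos\frac{tx}\pi)\frac{dt}{t^2}=\frac{|x|}2$. The second follows from the first.

For the third, the limit $x\to\infty$ fixes $|\tau(u)|=F_\infty^4\,|4\sinh u\sinh\frac u\nu|$. One then uses, with $a=1$ and $a=\nu$,
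$$-\log\Big|2\sinh\frac{x+i\pi y}a\Big|=-\frac{|x|}a+\int_0^\infty\frac{dt}t\Big[\frac{\cosh t(\frac a2-|y|)}{\sinh\frac{at}2}-\frac2{at}\Big]\cos\frac{tx}\pi,\qquad|y|\le a .$$

## 4 The Thirring model

The material of this section is taken from [6, 7]. An operator $\mathcal O$ of charge $q\ge0$ has form factors for $n=q+2m$ particles. They are the covectors
$$F_n^{\mathcal O}(\underline\theta)=\int_{\mathcal C}d^mu\,\prod_{i<j}F(\theta_i-\theta_j)\prod_{i,a}\phi(\theta_i-u_a)\prod_{a<b}\tau(u_a-u_b)\;p_n(\underline\theta,\underline u)\;\Omega\,\mathsf C(u_1)\cdots\mathsf C(u_m), \tag{4.1}$$
where $\Omega$ is the unit covector made of solitons only. For real rapidities, $\mathcal C$ is a line just below $\operatorname{Im}u=-\pi$, together with clockwise circles around the points $\theta_i$. The vacuum expectation value $F_0^{\mathcal O}$ may be any constant.

The function $p_n$ selects the operator. It contains a normalisation of modulus $\text{const}\cdot|\varkappa|^m/m!$, with $\varkappa=-F'(0)^2/\pi$. With $r_\pm=\sum e^{-\theta_i}\sum e^{u_a}\pm\sum e^{\theta_i}\sum e^{-u_a}$, the remaining factor is:

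| operator | $q$ | factor |
|---|---|---|
| components of $\psi$ | 1 | $e^{\pm(\sum u_a-\frac12\sum\theta_i)}$ |
| $\bar\psi\psi$ and $T^{+-}$ | 0 | $r_-$ |
| $\bar\psi\gamma_5\psi$ | 0 | $r_+$ |
| $j^\pm$ | 0 | $r_+/\sum e^{\mp\theta_i}$ |
| $T^{\pm\pm}$ | 0 | $r_-\sum e^{\pm\theta_i}/\sum e^{\mp\theta_i}$ |

The form factors of $\bar\psi$ follow by charge conjugation and obey the same bounds as those of $\psi$.

We call $\mathcal O$ *admissible* if $p_n$ is entire in $\underline u$ and, for $\theta_i\in[-\Theta,\Theta]$ and $|\operatorname{Im}u_a|\le2\pi$,
$$|p_n|\le\frac{C^{n+1}}{m!}\exp\Big[C\Theta+\sigma\Big(2\sum\operatorname{Re}u_a-\sum\theta_i\Big)+L\max_a|\operatorname{Re}u_a|\Big], \tag{4.2}$$
where $\sigma\in\mathbb R$ and $L\ge0$ satisfy
$$\delta:=2\kappa(q+2)-2|\sigma|-L>0 .$$
Since $4\kappa>1$, all operators in the table are admissible. For $\psi$ take $\sigma=\pm\frac12$ and $L=0$. For the others take $\sigma=0$ and $L=1$.

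In section 6.2 we will also use [6, Theorem 4.1] and [7, Theorem 1]. They state that these form factors satisfy:

- **(i)** $F^{\mathcal O}_{\dots ij\dots}(\dots,\theta_i,\theta_j,\dots)=F^{\mathcal O}_{\dots ji\dots}(\dots,\theta_j,\theta_i,\dots)\,\mathsf S_{ij}(\theta_i-\theta_j)$.
- **(ii)** $F^{\mathcal O}_{1\dots n}(\theta_1+2\pi i,\theta_2,\dots,\theta_n)=\pm F^{\mathcal O}_{2\dots n1}(\theta_2,\dots,\theta_n,\theta_1)$.
- **(iii)** At $\theta_1-\theta_2=i\pi$ there is a simple pole with residue $2i\,\mathbf C_{12}F^{\mathcal O}_{3\dots n}\,(1\mp\mathsf S_{2n}\cdots\mathsf S_{23})$, where $\mathbf C$ is charge conjugation.

The statistical signs will play no role.

## 5 Form factors as a Coulomb gas

### 5.1 Four species

Let the $\theta_i$ be real and distinct. We move each contour in (4.1) to the line $\operatorname{Im}u=-\frac\pi2$. For fixed $n$ and $\underline\theta$, the integrand is $O(e^{-\delta\sum|\operatorname{Re}u_a|})$ away from its poles, so this is allowed. The decay follows from $|F(\theta)|\asymp e^{\kappa|\operatorname{Re}\theta|}$ and the elementary inequality (5.5) below, taken with $\ell=0$.

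The only poles involved are the simple poles of $\phi(\theta_i-u)$ at $u=\theta_i$ and $u=\theta_i-i\pi$. Their residues have modulus $1/|F'(0)|$. Two variables cannot be attached to the same $\theta_i$, because $\tau(0)=\tau(\pm i\pi)=0$. Each resulting term is therefore a configuration of particles on the real line:

| species $\alpha$ | constituents | position | charge $e_\alpha$ |
|---|---|---|---|
| 1 | $\theta_i$ alone | $\theta_i$ | $1$ |
| 2 | $\theta_i$ and $u=\theta_i$ | $\theta_i$ | $-1$ |
| 3 | $\theta_i$ and $u=\theta_i-i\pi$ | $\theta_i$ | $-1$ |
| 4 | $u=x-\frac{i\pi}2$, integrated over $x$ | $x$ | $-2$ |

The total charge is $q$. By Lemma 1, the Bethe covector has norm at most $1$ in every term.

The remaining factors $F,\phi,\tau$ have total modulus $\prod_{r<s}w_{\alpha_r\alpha_s}(x_r-x_s)$, where $x_r$ and $\alpha_r$ are the position and species of particle $r$. By (3.3), $w_{\alpha\beta}$ has charge product $e_\alpha e_\beta$, and the kernels form the symmetric matrix
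$$\begin{gathered}
K_{11}=K_{22}=K_{33}=\frac{\lambda\cosh t}{4\mathsf c^2},\qquad K_{44}=\lambda,\qquad K_{12}=K_{13}=-\frac\lambda{4\mathsf c^2},\qquad K_{14}=-\frac\lambda{2\mathsf c},\\
K_{23}=K_{11}+2\lambda\mathsf s^2-4\mathsf s\mathsf c,\qquad K_{24}=K_{34}=K_{14}+\lambda\mathsf c-2\mathsf s .
\end{gathered}$$

### 5.2 Positivity

For $\rho\in\mathbb R^4$ put $\rho_\theta=\rho_1+\rho_2+\rho_3$ and $\rho_\pm=\rho_2\pm\rho_3$. Then
$$\rho^TK\rho=\frac{\lambda\cosh t}{4\mathsf c^2}\rho_\theta^2-\lambda\rho_\theta\rho_+-\frac\lambda{\mathsf c}\rho_\theta\rho_4+(\lambda\mathsf c-2\mathsf s)(\mathsf c\rho_+^2+2\rho_+\rho_4)+\lambda\rho_4^2+(2\mathsf s\mathsf c-\lambda\mathsf s^2)\rho_-^2 .$$
Completing squares, first in $\rho_4$ and then in $\rho_\theta$, gives the central identity of the proof:
$$\begin{aligned}
\rho^TK\rho={}&\lambda\Big[\rho_4+\Big(\mathsf c-\frac{2\mathsf s}\lambda\Big)\rho_+-\frac{\rho_\theta}{2\mathsf c}\Big]^2+\frac{\lambda\mathsf s^2}{2\mathsf c^2}\Big[\rho_\theta-\frac{2\mathsf c}{\lambda\mathsf s}\rho_+\Big]^2\\
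&+\frac{\sinh t}\lambda\Big(\coth\frac{\nu t}2-\tanh\frac t2\Big)\rho_+^2+\mathsf s^2\Big(\coth\frac t2-\coth\frac{\nu t}2\Big)\rho_-^2 .
\end{aligned}\tag{5.1}$$
All four coefficients are strictly positive for $\nu>1$. As $t\to0$ they behave like $\frac{8\kappa}t$, $\kappa t$, $\frac t{1+\nu}$ and $\frac t2(1-\frac1\nu)$, while the triangular change of variables has an invertible limit.

Write $\mathbf e=(1,-1,-1,-2)^T$ and $D=\operatorname{diag}(1,1,1,2)$. The entries of $K$ are odd in $t$, and inspection gives
$$K=\frac{2\kappa}t\mathbf e\mathbf e^T+tK'+O(t^3)\quad(t\to0),\qquad K=D+O(e^{-ct})\quad(t\to\infty),$$
with a constant matrix $K'$. Together with (5.1), this shows that $K(t)\ge c\min(t,1)$. In particular $K'$ is positive definite on $\mathbf e^\perp$.

We now remove the long-range part, smeared over a length $\ell$, and the short-range repulsion. Let $\omega(t)=\big(\sin\frac{\ell t}\pi\big/\frac{\ell t}\pi\big)^2$.

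**Lemma 2.** *For $\ell$ large and $\varepsilon>0$ small, the matrix*
$$\widetilde K(t)=K(t)-\frac{2\kappa\,\omega(t)}t\mathbf e\mathbf e^T-\frac{\varepsilon t}{1+\varepsilon t}D$$
*is positive semidefinite for all $t>0$, and $\int_0^\infty\|\widetilde K\|\,dt/t<\infty$.*

*Proof.* Let $K^\ell$ denote the first two terms. Since $K'>0$ on $\mathbf e^\perp$, we have $K'+A\,\mathbf e\mathbf e^T>0$ for some $A>0$. Near $t=0$,
$$\frac{K^\ell}t=K'+2\kappa\frac{1-\omega}{t^2}\mathbf e\mathbf e^T+O(t^2),$$
with a remainder independent of $\ell$. For $t\le t_0$ we have $(1-\omega)/t^2\ge\frac14\min(\ell^2/\pi^2,t_0^{-2})$. So $K^\ell\ge ct$ on $(0,t_0]$, if $t_0$ is small and $\ell$ is large. For $t\ge t_0$ the subtracted term is $O(\ell^{-2}t_0^{-3})$, while $K$ is bounded below by a positive constant. Enlarging $\ell$, we obtain $K^\ell\ge c_1\min(t,1)$ for all $t$, with $c_1>0$.

Choose $t_1\ge2$ such that $\|K^\ell-D\|\le1/t$ for $t\ge t_1$, and take $\varepsilon\le\min(\frac12,\frac{c_1}{2t_1})$. For $t\ge t_1$,
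$$\widetilde K=K^\ell-D+\frac D{1+\varepsilon t}\ge0,$$
because $1+\varepsilon t\le t$. For $t\le t_1$ we have $\widetilde K\ge c_1t/t_1-2\varepsilon t\ge0$. Finally, $\widetilde K$ is $O(t)$ at zero and $O(1/t)$ at infinity. ∎

### 5.3 Stability

Let $\chi$ be the uniform probability density on $[-\ell,\ell]$. For a configuration of particles, let
$$Q(x)=\sum_re_{\alpha_r}\int_{-\infty}^x\chi(y-x_r)\,dy$$
be the smeared charge to the left of $x$.

**Lemma 3.** *There is a strictly positive decreasing function $P$ on $(0,\infty)$ such that, for any $N$ particles at distinct positions with total charge $q$,*
$$\sum_{r<s}\log w_{\alpha_r\alpha_s}(x_r-x_s)\le C(N+q^2)+\kappa\int Q(q-Q)\,dx-\sum_{r<s,\ \alpha_r=\alpha_s}P(|x_r-x_s|). \tag{5.2}$$

*Proof.* Define
$$h(x)=(|\cdot|*\chi*\chi)(x)=2\int_0^\infty\Big(1-\omega\cos\frac{tx}\pi\Big)\frac{dt}{t^2},\qquad V(x)=\int_0^\infty\widetilde K(t)\cos\frac{tx}\pi\,\frac{dt}t,$$
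$$P(x)=\int_0^\infty\frac{\varepsilon\cos(tx/\pi)}{1+\varepsilon t}\,dt=\int_0^\infty\frac{v\,e^{-v}\,dv}{v^2+(x/\pi\varepsilon)^2}.$$
The last form shows that $P$ is positive and decreasing. Equation (3.2) becomes
$$\log w_{\alpha\beta}=e_\alpha e_\beta(\log F_\infty+\kappa h)-V_{\alpha\beta}-D_{\alpha\beta}P .$$

We sum over pairs. The constant term contributes $\frac12(q^2-\sum e_{\alpha_r}^2)\log F_\infty$. By Lemma 2, $V(0)$ is finite and $\sum_{r,s}V_{\alpha_r\alpha_s}(x_r-x_s)\ge0$. Hence $-\sum_{r<s}V\le CN$.

Lastly, write $|x-y|$ as the length of the set of points separating $x$ from $y$. This gives
$$\frac12\sum_{r,s}e_{\alpha_r}e_{\alpha_s}h(x_r-x_s)=\int Q(q-Q)\,dx,$$
and the diagonal terms are $O(N)$. ∎

### 5.4 The bound

**Theorem 1.** *Let $\nu>1$ and let $\mathcal O$ be admissible. There are $B,C,c>0$ such that, for all $n$, all $\Theta\ge0$ and all $\underline\theta\in[-\Theta,\Theta]^n$,*
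$$\|F_n^{\mathcal O}(\underline\theta)\|\le C^{n+1}\exp\Big[B\Theta-\frac{c\,n^2}{1+\Theta}\Big]. \tag{5.3}$$

*Proof.* By continuity we may take the $\theta_i$ distinct. Consider one term of section 5.1. It has $N\le2n$ particles.

*Repulsion.* Cut $[-\Theta,\Theta]$ into at most $2\Theta+1$ intervals of length at most $1$. Sort the $n$ particles of species 1, 2, 3 by interval and by species. By Cauchy-Schwarz, at least $\frac12\big(\frac{n^2}{3(2\Theta+1)}-n\big)$ pairs fall in the same class. Each contributes at least $P(1)$, so the last sum in (5.2) is at least $cn^2/(1+\Theta)-Cn$.

*Confinement.* We have
$$2\sum\operatorname{Re}u_a-\sum\theta_i=-\sum e_{\alpha_r}x_r=\int(Q-q\mathbb 1_{x>0})\,dx .$$
The integral in (5.2) and the $\sigma$-term in (4.2) thus combine into $\int\Phi\,dx$, with
$$\Phi=\kappa Q(q-Q)+\sigma(Q-q\mathbb 1_{x>0}).$$
This is bounded above by a constant, so the region $|x|\le\Theta+\ell$ contributes at most $C(1+\Theta)$.

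For $x>\Theta+\ell$ we have $Q=q+2k$, where $k(x)\ge0$ is the smeared number of particles of species 4 to the right of $x$. For $x<-\Theta-\ell$ we have $Q=-2k$, with $k$ counting those to the left. In both cases
$$\Phi\le-k\,(2\kappa q+4\kappa k-2|\sigma|). \tag{5.4}$$
Let $x_*$ be the position of the outermost particle on the right. For $\Theta+\ell<x<x_*-\ell$ we have $k\ge1$, and (5.4) gives $\Phi\le-\delta k-L$. Beyond that, $k$ and $\Phi$ vanish outside an interval of length $2\ell$, on which $\Phi\le-\delta k+C$. The left side is identical.

By Jensen's inequality, the integral of $k$ over both sides is at least $\sum_{\alpha_r=4}(|x_r|-\Theta-\ell)_+$. Therefore
$$\int\Phi\,dx+L\max_a|\operatorname{Re}u_a|\le C(1+\Theta)-\delta\sum_{\alpha_r=4}(|x_r|-\Theta-\ell)_+ . \tag{5.5}$$

*Summation.* By (5.5), each remaining integration gives a factor at most $I=2(\Theta+\ell+1/\delta)$. There are $\binom mj\frac{n!}{(n-j)!}2^j$ terms with $j$ residues. With the factor $1/m!$ of (4.2), the sum over all terms costs at most
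$$\sum_{j=0}^m\binom nj\Big(\frac{4\pi}{|F'(0)|}\Big)^j\frac{I^{m-j}}{(m-j)!}\le C^ne^{I}.$$
Collecting the factors gives (5.3). ∎

## 6 Correlation functions

### 6.1 Two points

We normalise states by $\langle\theta'|\theta\rangle=4\pi\delta(\theta'-\theta)$. The correlator of $\mathcal O$ and $\mathcal O^\dagger$ at Euclidean time separation $R$ is the series
$$W(R)=\sum_nW_n(R),\qquad W_n(R)=\frac1{n!}\int\frac{d^n\theta}{(4\pi)^n}\,\|F_n^{\mathcal O}(\underline\theta)\|^2\,e^{-MR\sum\cosh\theta_i}.$$

**Theorem 2.** *Let $\nu>1$ and let $\mathcal O$ be admissible.*

1. *For every $R>0$ the series converges, and $W_n(R)\le e^{-cn^2/\log n}$ for $n\ge n_0(R)$.*
2. *$W(R)\le C(MR)^{-C}$ for $MR\le1$.*
3. *The real-time two-point series converges to a tempered distribution.*

*Proof.* Put $r=MR$ and apply (5.3) with $\Theta=\max|\theta_i|$. We use half of the exponential damping to do the integrals, and keep the other half for the largest rapidity:
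$$W_n\le C\,\frac{\big(CK_0(r/2)\big)^n}{n!}\;\sup_{\Theta\ge0}\exp\Big[2B\Theta-\frac{2cn^2}{1+\Theta}-\frac r2\cosh\Theta\Big].$$
Here $K_0$ is the modified Bessel function.

The prefactor is bounded in $n$. For $\Theta\le3\log n$ the exponent is at most $6B\log n-2cn^2/(1+3\log n)$. For $\Theta\ge3\log n$ and $n$ large it is at most $-rn^3/8$. This proves 1.

For $r\le1$ the supremum is at most $Cr^{-2B}$. The prefactors sum to $Ce^{CK_0(r/2)}\le Cr^{-C}$, which proves 2.

The real-time series is the Fourier transform of a sum of positive measures in the total momentum. Their total mass at energies below $E$ is at most $e\,W(1/E)$, which is polynomially bounded by 2. This proves 3. ∎

Correlators of two different admissible operators are covered by Cauchy-Schwarz.

### 6.2 Crossing

From now on $\mathcal O$ is a component of $\psi$ or $\bar\psi$, or one of $\bar\psi\psi$ and $\bar\psi\gamma_5\psi$. For these, $p_n$ is entire in $\underline\theta$ too. We first check that there are no unwanted singularities.

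**Lemma 4.** *Near the region where $0\le\operatorname{Im}(\theta_i-\theta_j)\le2\pi$ for all $i<j$, the only singularities of $F_n^{\mathcal O}$ are the kinematical poles $\theta_i-\theta_j=i\pi$.*

*Proof.* We use the coordinate form of the Bethe covector [18]. Each component is a sum of products with two kinds of factors. There is a factor $(S/S_T)(\pm(u_a-u_b))$ for each pair, whose denominator is cancelled by $\tau$. There is also, for each $u_a$, a factor
$$\prod_{j<r}S_T(\theta_j-u_a)\;S_R(\theta_r-u_a)\prod_{j>r}S(\theta_j-u_a)$$
for some site $r$. So (4.1) can be singular only when a single contour is pinched.

Let $\Lambda=\{i\pi(2k+\nu k'):k,k'=0,1,\dots\}$ and $z=u_a-\theta_j$. The functional equations of $F$ show that $\phi$ has its poles in $-\Lambda$ and $i\pi+\Lambda$. They also give:

| factor at site $j$ | poles below the contour | poles above the contour |
|---|---|---|
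| $(\phi S)(-z)=\phi(z)$ | $-\Lambda$ | $i\pi+\Lambda$ |
| $(\phi S_T)(-z)=\phi(z+2\pi i)$ | $-2\pi i-\Lambda$ | $-i\pi+\Lambda$ |
| $(\phi S_R)(-z)$ | $-\Lambda$ | $-i\pi+\Lambda$ |

An upper pole of site $i$ meets a lower pole of site $j$ only if $\theta_i-\theta_j\in i\pi-\Lambda$. If $i>j$, then site $i$ carries $S$ or site $j$ carries $S_T$, and the condition becomes $\theta_i-\theta_j\in-i\pi-\Lambda$.

For $i<j$, all pinches therefore lie at $\theta_i-\theta_j\in i\pi\pm\Lambda$. The non-zero elements of $\Lambda$ have modulus greater than $\pi$, which proves the claim. ∎

For $l$ outgoing and $n$ incoming particles put
$$G_{l,n}(\underline\eta;\underline\theta)=F^{\mathcal O}_{l+n}(\eta_l+i\pi,\dots,\eta_1+i\pi,\theta_1,\dots,\theta_n),$$
with the first $l$ indices raised by charge conjugation. We regard it as an integral kernel for the measure $\prod d\theta/4\pi$. For $\epsilon\in\{\pm\}^l$, let $G^\epsilon_{l,n}$ be its distributional boundary value at $\eta_i+i\epsilon_i0$. We write $G^\pm$ when all the signs agree.

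An *exchange operator* is a product of signs, permutations of particles, and multiplications by $\mathsf S$-matrices at real rapidity differences. It is unitary on $L^2$, and it preserves smoothness and support in a cube $[-\Theta,\Theta]^n$.

General matrix elements are defined by the crossing formula ([7, section 5], see also [5]). It has the form
$$\langle\underline\eta|\mathcal O(0)|\underline\theta\rangle=\mathcal O_{l,n}=\sum U\,\big(G^-_{l-k,n-k}\otimes\mathbb 1_k\big)\,U'. \tag{6.1}$$
The sum runs over the at most $(n+1)^l$ ways of pairing $k\ge0$ outgoing with $k$ incoming particles. Here $\mathbb 1_k$ is the product of the $k$ factors $4\pi\delta(\eta_i-\theta_j)$, and $U,U'$ are exchange operators depending on the pairing.

**Lemma 5.** *If $\epsilon$ and $\epsilon'$ differ in one entry, then $G^\epsilon_{l,n}-G^{\epsilon'}_{l,n}$ is a sum of $2n$ terms $U(G^{\epsilon''}_{l-1,n-1}\otimes\mathbb 1_1)U'$, with exchange operators $U,U'$.*

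*Proof.* Let the entry be the $i$-th, and keep the other $\eta$'s slightly off the real axis. By Lemma 4, the jump across real $\eta_i$ is $\mp2\pi i\sum_j\delta(\eta_i-\theta_j)\operatorname{Res}_{\eta_i=\theta_j}G_{l,n}$.

To find the residue, make $\eta_i+i\pi$ and $\theta_j$ adjacent by (i). This produces an exchange operator on each side. Then move the other outgoing particles to the end by (ii), where their rapidities become $\eta_k-i\pi$, and apply (iii).

This gives two terms. In the second, the $\mathsf S$-matrices involving incoming particles have real arguments. Those involving outgoing particles have arguments $i\pi-(\eta_k-\eta_i)$. By crossing they become the unitary matrices $\mathsf S(\eta_k-\eta_i)$ acting on outgoing indices. The numerical factor has modulus $4\pi$, as required for $\mathbb 1_1$. Finally, let the other $\eta$'s tend to the real axis. ∎

### 6.3 Operator bounds

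For a kernel $G$, let $\|G\|_\Theta$ be the supremum of $|\langle v',Gv\rangle|$ over smooth $L^2$-unit vectors $v',v$ supported where all rapidities lie in $[-\Theta,\Theta]$. This norm is not increased by exchange operators or by tensoring with $\mathbb 1_k$.

**Lemma 6.** *With $N=\max(l,n,2)$,*
$$\|\mathcal O_{l,n}\|_\Theta\le\exp\Big[CN\log N+C\sqrt N\,\Theta-c\,|l-n|\,N^{1/4}\Big]. \tag{6.2}$$

*Proof.* Fix $b\ge2(B+1)$ and set
$$X_{l,n}=\max_\epsilon\,\sup_\Theta\,e^{-b\Theta}\|G^\epsilon_{l,n}\|_\Theta .$$
By Lemma 5, any two boundary values satisfy
$$\|G^\epsilon_{l,n}-G^{\epsilon'}_{l,n}\|_\Theta\le2ln\,X_{l-1,n-1}\,e^{b\Theta}. \tag{6.3}$$

Take $v',v$ as above. Let $Z(\zeta)=\langle v',G_{l,n}(\underline\eta+\zeta;\underline\theta)\,v\rangle$, where every $\eta_i$ is shifted by $\zeta$. By Lemma 4, $Z$ is holomorphic for $0<|\operatorname{Im}\zeta|\le\pi$. Its boundary values on the real axis are the smooth functions $\langle\mathcal T_sv',G^\pm v\rangle$, where $\mathcal T_s$ translates all outgoing rapidities by $s$.

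For fixed $l,n$, the function $Z$ grows at most exponentially in $|\operatorname{Re}\zeta|$. Indeed, once the two groups of rapidities are far apart, the contours in (4.1) can be kept at a fixed distance from all poles. All factors then have exponential bounds, and the decay noted in section 5.1 sets in beyond the rapidities.

We may therefore add Cauchy's formulas for the two strips, with a Gaussian weight:
$$2\pi i\,\langle v',G^-v\rangle=\Big(\int_{\mathbb R-i\pi}-\int_{\mathbb R+i\pi}\Big)Z(\zeta)\,e^{-b^2\zeta^2}\frac{d\zeta}\zeta+\int_{\mathbb R}\big\langle\mathcal T_sv',(G^+-G^-)v\big\rangle\frac{e^{-b^2s^2}ds}{s+i0}. \tag{6.4}$$

*The outer lines.* By (ii), the kernel at $\zeta=s\pm i\pi$ is a form factor with $d=l+n$ real rapidities, bounded in modulus by $\Theta'=\Theta+|s|$. We estimate its Hilbert-Schmidt norm by Theorem 1, using $\Theta^{d/2}\le d!\,e^\Theta$:
$$|Z(s\pm i\pi)|\le C^{d+1}d!\,e^{(B+1)\Theta'-cd^2/(1+\Theta')}\le C^{d+1}d!\,e^{b\Theta'+b/2-d\sqrt{2cb}} .$$
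The second step uses $\frac b2(1+\Theta')+\frac{cd^2}{1+\Theta'}\ge d\sqrt{2cb}$. On these lines the Gaussian has modulus $e^{\pi^2b^2-b^2s^2}$. The first term of (6.4) is thus at most $C^{d+1}d!\,e^{11b^2-d\sqrt{2cb}+b\Theta}$.

*The jump.* The part $|s|<1/b$ of the second term equals $\langle\tilde v,(G^+-G^-)v\rangle$. Here $\tilde v$ is the integral of $\mathcal T_sv'$ against $\mathbb 1_{|s|<1/b}\,e^{-b^2s^2}/(s-i0)$. This distribution has a bounded Fourier transform, and by scaling the bound does not depend on $b$. So $\|\tilde v\|\le C$ by Plancherel. Moreover $\tilde v$ is smooth and supported in the cube of size $\Theta+1/b$.

For $|s|>1/b$ we apply (6.3) with $\Theta+|s|$, and note that $\int_{|s|>1/b}e^{b|s|-b^2s^2}ds/|s|$ does not depend on $b$. The second term of (6.4) is therefore at most $C\,ln\,X_{l-1,n-1}e^{b\Theta}$.

*Recursion.* Using (6.3) once more to pass from $G^-$ to any $G^\epsilon$, we find
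$$X_{l,n}\le C^{d+1}d!\,e^{11b^2-d\sqrt{2cb}}+C\,ln\,X_{l-1,n-1},$$
with $C$ independent of $b$. The last term is absent if $l$ or $n$ is zero.

The recursion preserves $l-n$, so every $d$ that occurs lies between $|l-n|$ and $2N$. Hence, for all $k$,
$$X_{l-k,n-k}\le\exp\big[CN\log N+11b^2-|l-n|\sqrt{2cb}\big].$$
Insert this in (6.1) and choose $b=2(B+1)\sqrt N$. ∎

### 6.4 Any number of points

Let $H$ be the Hamiltonian on the Fock space of $\mathsf S$-symmetric wave functions. Let $\Pi_{n,j}$ project on states with $n$ particles and energy in $[jM,(j+1)M)$. Define
$$\mathcal D=\big\{\Psi:\ \|\Pi_{n,j}\Psi\|\le C_\Psi\,e^{-n^a-j^\gamma}\ \text{for some }a>1,\ \gamma>0\big\}.$$
This is a dense subspace containing the vacuum.

We use test functions $f$ whose Fourier transform, with all its derivatives, is $O(e^{-|k|^\alpha})$ for some $\alpha>0$. The class contains all compactly supported Gevrey functions, so supports can be arbitrarily small.

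**Theorem 3.** *Let $\nu>1$, and let $\mathcal O$ be any of the fields of section 6.2. For $f$ as above and $R>0$, the matrix elements (6.1) define operators $\mathcal O(f)$ and $e^{-RH}\mathcal O(0)$ which map $\mathcal D$ into itself. For every $k$, the sums over intermediate states for*
$$\langle0|\mathcal O_1(f_1)\cdots\mathcal O_k(f_k)|0\rangle\qquad\text{and}\qquad\langle0|\mathcal O_1(0,x_1)\,e^{-R_1H}\cdots e^{-R_{k-1}H}\,\mathcal O_k(0,x_k)|0\rangle$$
*converge absolutely, for all $R_i>0$ and all spatial positions $x_i$.*

*Proof.* Constants may now depend on $f$, $R$ and $\Psi$. Put $N=\max(l,n,2)$ and $J=\max(i,j)$. On the range of $\Pi_{n,j}$ all rapidities satisfy $|\theta|<\log(2j+2)$. The Fock-space normalisation only adds a factor $1/\sqrt{l!\,n!}$. So the block $\Pi_{l,i}\mathcal O(0)\Pi_{n,j}$ is bounded by (6.2), with $\Theta=\log(2J+2)$.

The block of $\mathcal O(f)$ is the integral of the translates of this block against $f$. It involves only energy transfers within $M$ of $(i-j)M$. We may therefore cut off the Fourier transform of $f$ smoothly to a slightly larger window. The resulting function has $L^1$ norm at most $Ce^{-c|i-j|^\alpha}$.

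Let $\Psi\in\mathcal D$. We may assume $a\le\frac54$ and $\gamma\le\min(\alpha,1)$. Then
$$\|\Pi_{l,i}\mathcal O(f)\Pi_{n,j}\|\,\|\Pi_{n,j}\Psi\|\le C\exp\Big[CN\log N+C\sqrt N\log(2J+2)-c|l-n|N^{1/4}-n^a-c|i-j|^\alpha-j^\gamma\Big].$$

For $N>2$, either $n\ge N/2$ or $|l-n|\ge N/2$. Likewise, either $j\ge J/2$ or $|i-j|\ge J/2$. The negative terms are thus at most $C-c(N^a+J^\gamma)$. The positive terms are at most $CN\log N+C\log^2(2J+2)$, which is of lower order since $a>1$.

The whole expression is therefore at most $Ce^{-c(N^a+J^\gamma)}$. Its sum over $n$ and $j$ is at most $Ce^{-l^{a'}-i^{\gamma'}}$, for any $1<a'<a$ and $0<\gamma'<\gamma$. Hence $\mathcal O(f)\Psi\in\mathcal D$.

For $e^{-RH}\mathcal O(0)$, the factor $e^{-RMi}$ takes the place of $e^{-c|i-j|^\alpha}$. Spatial translations do not change block norms. Since we have bounded sums of norms, $k$ iterations starting from the vacuum give absolute convergence. ∎

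## 7 Conclusions

For $4\pi<\beta^2<8\pi$, the bootstrap expressions for the Thirring correlators are convergent series. The non-diagonal scattering costs nothing in the estimates, because unitarity and crossing make $\mathsf C(u)$ a contraction. The decay in the particle number comes from the sum of squares (5.1).

Three questions are not settled here.

- **Other couplings.** For $\nu<1$, breather poles invalidate Lemma 1 and produce further residues. Our constants also degenerate as $\nu\to1$ and as $\nu\to\infty$.
- **The full Wightman axioms.** We prove temperedness only for two points, since Theorem 3 uses a test-function class smaller than Schwartz space. We have not revisited local commutativity, for which the arguments of [5, 9] take convergence as a hypothesis.
- **The Lagrangian theory.** We take the bootstrap form factors as the definition of the fields. We do not prove that the resulting correlators equal those of a functional integral.
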